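\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A^3}
\newcommand{\SU}{\mathcal S}
\newcommand{\HH}{\mathcal H}
\newcommand{\Crit}{\mathrm{Crit}}

\begin{document}

\title{Quasisymmetric rigidity and the order of critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Clark and van Strien proved that topologically conjugate $C^3$ maps of the interval or circle are quasisymmetrically conjugate when corresponding critical points have the same integer order. For maps whose periodic orbits are all repelling, we remove this condition at every critical point outside the postcritical set. We also remove it for Fibonacci maps of orders greater than two.

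We then show that the theorem does not extend to all real orders. For every $1<\ell<2$ there are topologically conjugate unimodal maps of order $\ell$, with negative Schwarzian derivative, which are not quasisymmetrically conjugate. For generic combinatorics, a quasisymmetric conjugacy between such maps must even preserve multipliers. The same method shows that rigidity fails for $C^2$ maps with a non-degenerate critical point. The general case of non-integer orders greater than two remains open.
\end{abstract}

\maketitle

\section{Introduction and statements of main results}

Sullivan's rigidity programme asks whether two smooth one-dimensional maps which are topologically conjugate are also quasisymmetrically (qs) conjugate.

Let $M$ be $[0,1]$ or $S^1$. Let $\A$ be the class of maps $f\colon M\to M$ with $f(\partial M)\subset\partial M$ which are $C^3$, with $Df\ne0$, outside a finite set $\Crit(f)$ of interior points, and which near each $c\in\Crit(f)$ have the form
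\[
f(x)=f(c)\pm|\phi(x)|^{\ell}.
\]
Here $\phi$ is a $C^3$ diffeomorphism with $\phi(c)=0$, the sign may depend on the side of $c$, and the real number $\ell>1$ is the \emph{order} of $c$. We say that $c$ has \emph{integer order} if $\ell$ is an integer and $f=f(c)\pm\phi^\ell$ with a fixed sign. Clark and van Strien settled the problem for integer orders. For maps without parabolic cycles their result reads as follows.

\begin{thm}[{\cite[Theorem 1.2]{CvS}}]\label{thm:CvS}
Let $f,\tilde f\in\A$ have a periodic point and no parabolic cycles, and suppose that they are conjugate by a homeomorphism taking $\Crit(f)$ onto $\Crit(\tilde f)$. If corresponding critical points have the same integer order, then $f$ and $\tilde f$ are qs conjugate.
\end{thm}

This paper is about the condition on the orders. We first remove it in two situations. Let $P(f)$ be the closure of $\bigcup_{n\ge1}f^n(\Crit(f))$. We call a periodic orbit repelling if its multiplier has modulus greater than one.

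\begin{thm}[Critical points outside the postcritical set]\label{thm:free}
Let $f,\tilde f\in\A$ have a periodic point and only repelling periodic orbits, and suppose that they are conjugate by a homeomorphism $h$ taking $\Crit(f)$ onto $\Crit(\tilde f)$. Assume that $c$ and $h(c)$ have the same integer order for each $c\in\Crit(f)\cap P(f)$. Then $f$ and $\tilde f$ are qs conjugate, whatever the orders of the other critical points.
\end{thm}

\begin{thm}[Fibonacci maps]\label{thm:fib}
Let $\ell,\tilde\ell>2$ be real numbers. If $x\mapsto a-|x|^{\ell}$ and $x\mapsto\tilde a-|x|^{\tilde\ell}$ both have Fibonacci combinatorics, then they are qs conjugate on their invariant intervals.
\end{thm}

The statement one would like to have is Theorem~\ref{thm:CvS} with ``the same integer order'' replaced by ``the same order''. Our main result is that this statement is false.

\begin{thm}[Failure of rigidity below order two]\label{thm:counter}
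For every $\ell\in(1,2)$ there are unimodal maps $f,\tilde f\in\A$ of order $\ell$, with negative Schwarzian derivative and only repelling periodic orbits, which are topologically conjugate but not qs conjugate. One can take $f(x)=2t(1-|x|^\ell)-1$ on $[-1,1]$ for a suitable $t$.
\end{thm}

At order two, the smoothness cannot be lowered to $C^2$.

\begin{thm}[Failure of rigidity for $C^2$ maps]\label{thm:C2}
There is a $C^2$ unimodal map $f$ with a non-degenerate critical point which is topologically conjugate, but not qs conjugate, to a quadratic polynomial. Away from its critical point, $f$ is $C^3$ and has negative Schwarzian derivative.
\end{thm}

\begin{rem}
Only Theorem~\ref{thm:free} uses Theorem~\ref{thm:CvS}. All other proofs use real methods alone.
\end{rem}

\subsection{Previous results}

\subsubsection{Integer orders}
Rigidity of real quadratic polynomials is due to Lyubich \cite{L} and Graczyk--\'Swi\c atek \cite{GS}. Kozlovski, Shen and van Strien \cite{KSS} treated real polynomials whose critical points are real and of even order. These proofs, like that of \cite{CvS}, rely on complex extensions.

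\subsubsection{Arbitrary orders}
For non-integer orders, rigidity was known for special combinatorics. Examples are critically finite maps \cite{J1}, topologically exact maps without recurrent critical points \cite{Li}, and Feigenbaum maps \cite{J2}. Nowicki and van Strien \cite[Section 5]{NvS} treated the postcritical sets of Fibonacci maps of large order. For critical circle homeomorphisms, Estevez and de Faria \cite{EdF} proved rigidity with no condition at all on the orders. Benedicks and Rodrigues \cite{BR} have announced monotonicity of entropy in the power-law family for all $\ell>1$. That result concerns parameter space and does not conflict with Theorem~\ref{thm:counter}.

Order two is already known to be a threshold for decay of geometry \cite{LM,KN,Sh}. We know of no earlier counterexample to qs rigidity for unimodal maps in $\A$ of equal order with only repelling periodic orbits.

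\subsection{Necessity of assumptions}
Two questions are left open in \cite[Section 1.3]{CvS}. The first is whether Fibonacci maps of different large degrees are qs conjugate. Theorem~\ref{thm:fib} shows that they are. Its bound is optimal, since Fibonacci maps of orders $2$ and $4$ are not qs conjugate, as is explained there.

The second is whether rigidity fails for $C^2$ maps, as Clark and van Strien expected. Theorem~\ref{thm:C2} confirms this. In our example the chart $\phi$ is only known to be $C^1$, and we do not decide the variant in which $\phi$ is required to be $C^2$.

We neither prove nor disprove rigidity for general combinatorics when the common order is a non-integer greater than two.

\subsection{Statement of the main theorems}

\subsubsection{The class of maps}
Let $\SU$ be the set of $C^1$ maps $f\colon[-1,1]\to[-1,1]$ such that:
\begin{enumerate}
\item $f(\pm1)=-1$ and $Df(-1)>1$;
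\item away from $0$, the map $f$ is $C^3$, $xDf(x)<0$, and the Schwarzian derivative $Sf$ is negative;
\item $|Df(x)|/|x|^{\ell-1}\to\ell a_\pm$ as $x\to0^\pm$, for some $\ell>1$ and $a_\pm>0$.
\end{enumerate}
We call $\ell$ the order of $f$ and $\kappa=(a_-/a_+)^{1/\ell}$ its \emph{asymmetry}. Maps in $\SU\cap\A$ have $\kappa=1$. A conjugacy between two maps in $\SU$ is increasing and fixes $0$. Objects belonging to $\tilde f$ carry a tilde.

\subsubsection{Richly recurrent maps}
Let $N\ni0$ be an open interval. A unimodal map $f$ with turning point $0$ is \emph{richly recurrent on $N$} if the following holds. For every open interval $U\subset N$ and each of the two orientations, some iterate $f^n$ maps an open interval containing $f(0)$ homeomorphically onto $N$, with that orientation, and sends $f(0)$ into $U$.

This property is invariant under topological conjugacy. It holds for a residual set of tent maps, by Lemma~\ref{lem:tent}.

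\begin{thmx}\label{thm:A}
Let $f,\tilde f\in\SU$ be qs conjugate, and let $f$ be richly recurrent on $N$. Then:
\begin{enumerate}
\item $\ell=\tilde\ell$.
\item If $\ell<2$ and $\kappa=\tilde\kappa=1$, then every periodic orbit of $f$ which meets $N$ has the same multiplier as the corresponding orbit of $\tilde f$.
\item If $\ell=2$ and $\kappa=1$, then $\tilde\kappa=1$.
\end{enumerate}
\end{thmx}

Part (1) shows that equality of the orders is necessary for generic combinatorics. Parts (2) and (3) lead to Theorems~\ref{thm:counter} and~\ref{thm:C2}.

\subsubsection{Changing the order}
Theorem~\ref{thm:free} follows from the next result.

\begin{thmx}\label{thm:B}
Let $f\in\A$ have only repelling periodic orbits, let $c\in\Crit(f)\setminus P(f)$, and let $\ell'>1$. Then there is $f_1\in\A$ which has order $\ell'$ at $c$ and agrees with $f$ outside an arbitrarily small neighbourhood of $c$, such that:
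\begin{enumerate}
\item $f_1$ has only repelling periodic orbits and the same critical points and critical orbits as $f$;
\item $f_1$ is conjugate to $f$ by a qs homeomorphism fixing the critical points.
\end{enumerate}
\end{thmx}

\subsubsection{Bounded geometry}
Let $f\in\SU$ be even, with $0$ not periodic. A \emph{lap} of $f^n$ is a maximal interval on which $f^n$ is monotone. A point $p$ is precritical of \emph{depth} $j\ge0$ if $f^j(p)=0$. A precritical point $z>0$ is \emph{closest} if all precritical points in $(0,z)$ have greater depth.

We say that $f$ has \emph{bounded geometry} if the closest precritical points form an infinite sequence $z_0>z_1>\cdots$ and there is $\delta>0$ such that:
\begin{enumerate}
\item[(a)] $\delta\le z_{k+1}/z_k\le1-\delta$ for all $k$;
\item[(b)] if $f^n$ maps one of its laps onto $[-a,b]$ with $a,b>0$, then $\delta\le a/b\le1/\delta$, and no $z_k$ lies in $((1-\delta)a,a)$ or in $((1-\delta)b,b)$.
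\end{enumerate}

\begin{thmx}\label{thm:C}
Two even maps in $\SU$ with bounded geometry and the same kneading sequence are qs conjugate, whatever their orders. Every even Fibonacci map in $\SU$ of order greater than two has bounded geometry.
\end{thmx}

After an affine change of coordinates, this contains Theorem~\ref{thm:fib}.

\section{Ingredients of the paper and a sketch of the proof}

\subsection{The mechanism behind Theorem~\ref{thm:A}}
We study the limits of rescalings of the conjugacy. Rich recurrence lets us place the critical value at any point of such a limit and pull back through the critical point. Hence the set of limits is closed under one explicit operation, which we call folding.

Take $\kappa=\tilde\kappa=1$ for simplicity. One fold turns the three points $0,1,B$ into the four points $\pm1,\pm B^{1/\ell}$. A long sequence of folds with distant critical values acts like a M\"obius map, and sends one of these four points to infinity. We are left with three points again, and $B$ has been replaced by
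\[
\Phi(B)=\Big(\frac{B^{1/\ell}+1}{B^{1/\ell}-1}\Big)^2 .
\]
For $\ell=2$ this map is an involution, so it neither creates nor removes distortion. For $\ell<2$ it separates nearby orbits, and a conjugacy with any infinitesimal distortion must have unbounded distortion.

\subsection{Old and new ingredients}
Rescaling arguments are standard in rigidity theory, and folding is a local form of the Thurston--Sullivan pullback. For $\ell=2$ the map $\Phi$ is a form of the classical Landen transformation. The new point is that its analogue for $\ell<2$ is unstable and can be realized on the conjugacy.

Perturbing a critical point in the $C^2$ topology over a long range of scales, as we do in Section~\ref{sec:counter}, was used in \cite{CMMT} to spoil the convergence of renormalization. The construction of a nice interval in Section~\ref{sec:surgery} follows \cite{RL}. Section~\ref{sec:bg} combines Jiang's criterion of bounded nearby geometry \cite{J1} with estimates of the kind introduced in \cite{LM,KN,BKNS}.

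\section{Preliminary definitions and some tools}

\subsection{Quasisymmetric maps}
We write $a\asymp b$, and call $a$ and $b$ comparable, if $a/b$ is bounded above and below by positive constants. An increasing homeomorphism $h$ is \emph{$K$-qs} if $|h(I)|\le K|h(I')|$ for all adjacent intervals $I,I'$ of equal length. Compositions and inverses of qs maps are qs, and normalized $K$-qs maps form a compact family.

If $\psi\colon\R\to\R$ is $K$-qs and $\psi(0)=0$, then $1+1/K\le\psi(2x)/\psi(x)\le1+K$ for $x>0$. So there is $C=C(K)$ with
\begin{equation}\label{eq:qs}
C^{-1}\log\frac yx\le\log\frac{\psi(y)}{\psi(x)}\le C\log\frac yx\qquad(y\ge2x>0).
\end{equation}

\subsection{Distortion}
An interval $J$ is \emph{$\xi$-well inside} $T$ if both components $L,R$ of $T\setminus J$ have length at least $\xi|J|$. The distortion of $G$ on $J$ is the supremum of $|DG(x)/DG(y)|$ over $x,y\in J$. We use the following facts.
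\begin{enumerate}
\item[(K1)] Let $G$ be a diffeomorphism on $T$ with $SG\le0$. Then $G$ does not decrease the cross-ratio $|T||J|/(|L||R|)$. If $G(J)$ is $\xi$-well inside $G(T)$, the distortion of $G$ on $J$ is at most $(1+1/\xi)^2$ \cite[Section IV.1]{dMvS}.
\item[(K2)] Let $f\in\A$ have only repelling periodic orbits. If $f^n$ is a diffeomorphism on $T$ and $f^n(J)$ is $\xi$-well inside $f^n(T)$, then the distortion of $f^n$ on $J$ is bounded in terms of $f$ and $\xi$ only \cite[Theorem C]{vSV}.
\end{enumerate}

\subsection{Topological dynamics}
A \emph{homterval} is an interval on which all iterates are injective. The following facts are standard, see \cite[Chapter II]{dMvS}.
\begin{enumerate}
\item[(T1)] Maps in $\A$ have no wandering intervals \cite{vSV}. Hence they have no homtervals if all periodic orbits are repelling.
\item[(T2)] Two unimodal maps without homtervals, with non-periodic turning points and the same kneading sequence, are topologically conjugate.
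\item[(T3)] For $f\in\SU$, a non-repelling periodic orbit attracts $0$ (Singer's theorem). So there is no such orbit if the kneading sequence is not eventually periodic.
\item[(T4)] In a one-parameter family of unimodal maps which is continuous in the $C^1$ topology, every admissible kneading sequence between those of the two end parameters occurs.
\end{enumerate}

\section{Rescaled limits of a quasisymmetric conjugacy}

In this section we prove Theorem~\ref{thm:A}. Let $h$ be a $K$-qs conjugacy, so $h\circ f=\tilde f\circ h$, and write $v=f(0)$.

Let $\HH$ be the set of increasing homeomorphisms of $\R$ which are locally uniform limits of maps $B_n\circ h\circ A_n$. Here $A_n$ and $B_n$ are affine, $A_n(x)=y_n+r_nx$ with $r_n\to0$, and the points $y_n$ stay in a compact subset of $N$. The numbers $r_n\neq0$ may have either sign.

Every element of $\HH$ is $K$-qs, and by compactness every such sequence $A_n$ has a subsequence which produces an element of $\HH$. If $\psi\in\HH$ and $A,B$ are affine maps with the same orientation, then $B\circ\psi\circ A\in\HH$.

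\subsection{Folding}

\begin{lem}\label{lem:fold}
If $\psi\in\HH$ and $\psi(0)=0$, then $\HH$ contains the map
\[
\mathcal P\psi(x)=\begin{cases}\psi(x^\ell)^{1/\tilde\ell},&x\ge0,\\[2pt]
-\tilde\kappa^{-1}\,\psi(|\kappa x|^\ell)^{1/\tilde\ell},&x<0.\end{cases}
\]
\end{lem}

\begin{proof}
Let $\psi=\lim B_n\circ h\circ A_n$. By rich recurrence there is an iterate $G_n$ of $f$, mapping a neighbourhood of $v$ diffeomorphically onto $N$, such that $|G_n(v)-y_n|\le|r_n|/n$ and $G_n^{-1}\circ A_n$ is decreasing. Changing $A_n$ and $B_n$ by translations which do not affect the limit, we may assume that $y_n=G_n(v)$ and $B_n(h(y_n))=0$.

Let $\tilde G_n=h\circ G_n\circ h^{-1}$. This is an iterate of $\tilde f$ which maps a neighbourhood of $\tilde v$ diffeomorphically onto $h(N)$. For a fixed bounded interval $J$, the lengths of $A_n(J)$ and $B_n^{-1}(J)$ tend to zero, and for large $n$ these intervals lie in fixed compact subsets of $N$ and $h(N)$. So by (K1) there are positive numbers $\varepsilon_n,\tilde\varepsilon_n\to0$ such that, locally uniformly in $x$,
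\[
G_n^{-1}(A_n(x))=v-\varepsilon_n(x+o(1)),\qquad
\tilde G_n^{-1}(B_n^{-1}(x))=\tilde v-\tilde\varepsilon_n(x+o(1)).
\]
Since $h\circ G_n^{-1}=\tilde G_n^{-1}\circ h$, it follows that
\begin{equation}\label{eq:atv}
h(v-\varepsilon_nx)=\tilde v-\tilde\varepsilon_n(\psi(x)+o(1)).
\end{equation}

Put $\rho_n=(\varepsilon_n/a_+)^{1/\ell}$ and $\tilde\rho_n=(\tilde\varepsilon_n/\tilde a_+)^{1/\tilde\ell}$. Then $(v-f(\rho_nx))/\varepsilon_n$ converges locally uniformly to $x^\ell$ for $x\ge0$ and to $|\kappa x|^\ell$ for $x<0$. The analogous statement holds for $\tilde f$. Insert these limits and \eqref{eq:atv} into $\tilde f(h(\rho_nx))=h(f(\rho_nx))$. As $h$ preserves signs, we obtain $h(\rho_nx)/\tilde\rho_n\to\mathcal P\psi(x)$ locally uniformly. Since $0\in N$, this limit belongs to $\HH$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(1)]
Take $\psi\in\HH$ with $\psi(0)=0$ and $\psi(1)=1$. The maps $\mathcal P^k\psi$ are $K$-qs and fix $0$ and $1$. By \eqref{eq:qs},
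\[
1\asymp\log\mathcal P^k\psi(2)=\tilde\ell^{-k}\log\psi\big(2^{\ell^k}\big)\asymp(\ell/\tilde\ell)^k
\]
uniformly in $k$. Hence $\ell=\tilde\ell$.
\end{proof}

\subsection{Sending a point to infinity}
From now on $\ell=\tilde\ell$. Let $\Sigma$ be the closure in $(1,\infty)^2$ of the set
\[
\Big\{\Big(\frac yx,\frac{\psi(y)}{\psi(x)}\Big):\ \psi\in\HH,\ \psi(0)=0,\ 0<x<y\Big\}.
\]
By \eqref{eq:qs} and monotonicity, along any sequence in $\Sigma$,
\begin{equation}\label{eq:proper}
\text{one coordinate tends to $\infty$ if and only if the other does.}
\end{equation}
For $u_0<u_1<u_2<u_3$ write
\[
[u_0,u_1,u_2,u_3]=\frac{(u_2-u_0)(u_3-u_1)}{(u_1-u_0)(u_3-u_2)}.
\]

\begin{lem}\label{lem:mobius}
Let $\psi\in\HH$ and $u_0<u_1<u_2<u_3$. Then
\[
\big([u_0,u_1,u_2,u_3],\,[\psi(u_0),\psi(u_1),\psi(u_2),\psi(u_3)]\big)\in\Sigma .
\]
\end{lem}

\begin{proof}
After translations, the four points are $0<x_0<y_0<p_0$ and $\psi(0)=0$. Their cross-ratio is $(1/x_0-1/p_0)/(1/y_0-1/p_0)$. For $R>0$ define
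\[
\gamma_R(x)=\ell R\big(1-(1-x/R)^{1/\ell}\big),\qquad x\le R .
\]
This map is increasing and fixes $0$. The ratio $\gamma_R(x)/x$ is a continuous function of $x/R\in(0,1]$ and exceeds $1$. Taylor's formula gives
\begin{equation}\label{eq:taylor}
\frac1x-\frac1{\gamma_R(x)}=\frac{\ell-1}{2\ell R}\Big(1+O\Big(\frac xR\Big)\Big),\qquad 0<x\le R/2 .
\end{equation}
Note that $\gamma_R(x)$ is a decreasing affine function of $(R-x)^{1/\ell}$. So if we apply Lemma~\ref{lem:fold} to $u\mapsto\psi(R)-\psi(R-u)$ and change coordinates affinely, we obtain $\psi'\in\HH$ with
\begin{equation}\label{eq:weak}
\psi'(\gamma_R(x))=\gamma_{\psi(R)}(\psi(x))\qquad(x\le R).
\end{equation}
In particular $\psi'(0)=0$.

Fix a large $\Lambda$ and put $\psi_0=\psi$. Given $\psi_k$ and $x_k<y_k<p_k$, let $R_k=\Lambda p_k$. Let $\psi_{k+1}$ be obtained from $\psi_k$ by \eqref{eq:weak} with $R=R_k$, and let $x_{k+1},y_{k+1},p_{k+1}$ be the images of $x_k,y_k,p_k$ under $\gamma_{R_k}$.

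Write $\tilde x_k,\tilde y_k,\tilde p_k,\tilde R_k$ for the images of $x_k,y_k,p_k,R_k$ under $\psi_k$. By \eqref{eq:weak}, the first three evolve under $\gamma_{\tilde R_k}$. Since $\psi_k$ is $K$-qs, \eqref{eq:qs} gives
\[
\Lambda^{1/C}\le\tilde R_k/\tilde p_k\le\Lambda^C .
\]
Thus $p_{k+1}/p_k$ and $\tilde p_{k+1}/\tilde p_k$ are bounded below by a constant greater than $1$, and $p_k,\tilde p_k\to\infty$.

By \eqref{eq:taylor},
\[
\frac1{x_k}-\frac1{x_{k+1}}=\big(1+O(\Lambda^{-1})\big)\Big(\frac1{p_k}-\frac1{p_{k+1}}\Big).
\]
The differences on the right are positive, so summing over $k$ gives
\[
\lim_{k\to\infty}\frac1{x_k}=\frac1{x_0}-\frac{1+O(\Lambda^{-1})}{p_0}.
\]
The same formula holds for $y_k$. It also holds for $\tilde x_k$ and $\tilde y_k$, with $\tilde p_0$ in place of $p_0$ and with error $O(\Lambda^{-1/C})$. Each pair $(y_k/x_k,\tilde y_k/\tilde x_k)$ lies in $\Sigma$. Letting first $k\to\infty$ and then $\Lambda\to\infty$ proves the lemma.
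\end{proof}

\subsection{The induced dynamics on ratios}
For $B>1$ put
\[
\Phi(B)=1+\frac{A\,b}{(b-1)^2},\qquad\text{where } b=B^{1/\ell},\quad A=2+\kappa+\kappa^{-1}.
\]
Define $\tilde\Phi$ in the same way, using $\tilde\kappa$. Both maps are decreasing homeomorphisms of $(1,\infty)$. As $B\to\infty$ we have $\Phi(B)-1\sim A/b$, so $\Phi(B)^{1/\ell}-1\sim A/(\ell b)$. Therefore
\begin{equation}\label{eq:asym}
\Phi^2(B)\sim\frac{\ell^2}{A}\,B^{2/\ell}\qquad(B\to\infty).
\end{equation}

\begin{lem}\label{lem:inv}
If $(B,\tilde B)\in\Sigma$, then $(\Phi(B),\tilde\Phi(\tilde B))\in\Sigma$.
\end{lem}

\begin{proof}
By continuity we may assume that some $\psi\in\HH$ maps $0,1,B$ to $0,1,\tilde B$. Then $\mathcal P\psi$ maps $-b/\kappa,\,-1/\kappa,\,1,\,b$ to $-\tilde b/\tilde\kappa,\,-1/\tilde\kappa,\,1,\,\tilde b$, where $\tilde b=\tilde B^{1/\ell}$. Moreover
\[
[-b/\kappa,-1/\kappa,1,b]=\frac{(b+\kappa)(b+\kappa^{-1})}{(b-1)^2}=\Phi(B),
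\]
and likewise for the images. Now apply Lemma~\ref{lem:mobius} to $\mathcal P\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(2)]
Here $\tilde\Phi=\Phi$. The increasing map $\Phi^2$ has a fixed point, because $\Phi$ does. Since $\ell<2$, \eqref{eq:asym} shows that $\Phi^2(B)>B$ for large $B$. So $\Phi^2$ has a largest fixed point $B_*$, and $\Phi^{2n}(B)\to\infty$ if and only if $B>B_*$.

By Lemma~\ref{lem:inv} and \eqref{eq:proper}, every $(B,\tilde B)\in\Sigma$ satisfies $B>B_*$ if and only if $\tilde B>B_*$. Hence, by continuity and the invariance of $\HH$ under translations, every $\psi\in\HH$ satisfies
\[
\psi(a+B_*x)-\psi(a)=B_*\big(\psi(a+x)-\psi(a)\big)\qquad(a\in\R,\ x>0).
\]
So every chord of the graph of $\psi$ meets the graph at an interior point. A continuous function with this property is affine.

Let $q\in N$ be periodic with multiplier $\lambda$, and let $\tilde\lambda$ be the multiplier of $h(q)$. Choose $\psi\in\HH$ with $y_n=q$ for all $n$ and $\psi(0)=0$. Rescaling the conjugacy equation at $q$ gives $\psi(\lambda x)=\tilde\lambda\psi(x)$. Since $\psi$ is linear, $\lambda=\tilde\lambda$.
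\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(3)]
Here $\sqrt{\Phi(B)}=(b+1)/(b-1)$ with $b=\sqrt B$, so $\Phi^2$ is the identity. Suppose that $\tilde\kappa\ne1$. Then $\tilde A>4$. By \eqref{eq:asym} there are $\lambda<1$ and $B_0$ with $\tilde\Phi^2(B)\le\lambda B$ for $B\ge B_0$.

Every $B>1$ is the first coordinate of some $(B,\tilde B)\in\Sigma$. All the pairs $(B,\tilde\Phi^{2n}(\tilde B))$ lie in $\Sigma$, and one of them has second coordinate at most $B_0$. As $B$ is arbitrary, this contradicts \eqref{eq:proper}.
\end{proof}

\section{Failure of quasisymmetric rigidity}\label{sec:counter}

\subsection{Rich recurrence is generic}
For $\sqrt2<s<2$ let $T_s(x)=1-s|x|$, acting on the interval $|x|\le1/(s-1)$. Let $\alpha=1/(1+s)$ be its orientation-reversing fixed point, and let $N_s=(-\alpha,\alpha)$. Recall that $T_s$ has entropy $\log s$ and that the preimages of $\alpha$ are dense.

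\begin{lem}\label{lem:tent}
For a residual set of $s\in(\sqrt2,2)$, the map $T_s$ is richly recurrent on $N_s$.
\end{lem}

\begin{proof}
Let $\mathcal M$ be the set of slopes for which the critical value $1$ is eventually mapped to $\alpha$. This set is dense. Indeed, over an interval of slopes disjoint from $\mathcal M$, the preimages of $\alpha$ move continuously and keep their order. The corresponding maps would then be conjugate, although their entropies differ.

Fix an orientation and an open interval $U\subset(-1,1)$ with rational endpoints. Let $\mathcal O$ be the set of $s$ for which some $T_s^n$ maps an open interval containing $1$ monotonically onto a neighbourhood of $\overline{N_s}$, with the given orientation, and $T_s^n(1)\in\alpha U$. The set $\mathcal O$ is open. It suffices to show that it accumulates at every $s_0\in\mathcal M$.

Choose $m$ with $T_{s_0}^m(1)=\alpha(s_0)$. The orbit of $1$ under $T_{s_0}$ avoids $0$. So for $s$ near $s_0$, the map $T_s^m$ sends a neighbourhood of $1$ monotonically onto a fixed neighbourhood $Y$ of $\alpha(s_0)$, and $T_s^m(1)$ is a polynomial in $s$. As $\alpha(s)$ is not a polynomial, there are $s_1$ arbitrarily close to $s_0$ at which $\Delta(s)=T_s^m(1)-\alpha(s)$ is non-zero.

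The inverse branches of $T_s$ are $g_\pm(y)=\pm(1-y)/s$, defined for $y<1$. Since $s>\sqrt2$, all the intervals $g_+^k(\overline{N_s})$ lie to the left of $1$, and $g_-\circ g_+$ maps $N_s$ into itself, reversing orientation. Fix $u\in U$, let $g$ be either the identity or $g_-\circ g_+$, and put
\[
p_k(s)=g_+^k(g(\alpha u))=\alpha+(-1/s)^k\big(g(\alpha u)-\alpha\big).
\]
The sign of $p_k-\alpha$ depends only on the parity of $k$. Choose the parity so that this is the sign of $\Delta(s_1)$. Then choose $g$ so that $T_s^m$, followed by the inverse of $g_+^k\circ g$, has the required orientation.

For large $k$ of this parity, the intermediate value theorem gives $s$ between $s_0$ and $s_1$ with $T_s^m(1)=p_k(s)$. Also $g_+^k(\overline{N_s})\subset Y$. Hence $s\in\mathcal O$.
\end{proof}

Call $s$ \emph{rich} if it satisfies the conclusion of Lemma~\ref{lem:tent}. The kneading sequence of $T_s$ is then not eventually periodic. By (T1)--(T3), a map in $\SU\cap\A$ with this kneading sequence has only repelling periodic orbits and is conjugate to $T_s$.

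For $F\in\SU$ with $F(0)=1$ we write $F_t=t(F+1)-1$.

\subsection{Orders below two}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $F(x)=1-2|x|^\ell$, and let $\{q,q'\}$ be an orbit of period two of $F$. It is repelling by (T3). Let $\beta$ be a $C^\infty$ function supported in a small neighbourhood of $q$, with $\beta(q)=0$ and $D\beta(q)\neq0$. For small $\varepsilon>0$, the map $\tilde F=F+\varepsilon\beta$ is concave and belongs to $\SU\cap\A$. It has the same orbit $\{q,q'\}$, with a different multiplier.

Choose $t_0<1$ so close to $1$ that, for all $t,\tilde t\in[t_0,1]$, the continuations of this orbit for $F_t$ and for $\tilde F_{\tilde t}$ have different multipliers.

The maps $F_1$ and $\tilde F_1$ have the maximal kneading sequence $RL^\infty$. By concavity, $F_{t_0}$ and $\tilde F_{t_0}$ move every point of $(-1,0]$ to the right, so their kneading sequences are smaller. The kneading sequence of $T_s$ tends to $RL^\infty$ as $s\to2$. By (T4) and Lemma~\ref{lem:tent}, there are a rich slope $s$ and parameters $t,\tilde t\in[t_0,1]$ such that $f=F_t$ and $\tilde f=\tilde F_{\tilde t}$ are both conjugate to $T_s$.

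The only orbit of period two of $T_s$ is $\{(1\pm s)/(1+s^2)\}$, and it meets $N_s$. So by Theorem~\ref{thm:A}(2), the maps $f$ and $\tilde f$ are not qs conjugate.
\end{proof}

\subsection{Maps of class $C^2$}

\begin{proof}[Proof of Theorem~\ref{thm:C2}]
For a $C^3$ function $\omega$ on $(-\infty,0]$ with $\omega(0)=0$, define
\[
F^\omega(x)=\begin{cases}1-2x^2,&-1\le x\le0,\\ 1-2x^2e^{\omega(\log x)},&0<x\le1.\end{cases}
\]
With $g(u)=2u+\omega(u)$, we have for $x>0$
\[
x^2SF^\omega(x)=\Big(Sg-\tfrac12(Dg)^2+\tfrac12\Big)(\log x)=-\tfrac32+O(\|\omega\|_{C^3}).
\]
Fix a small $\varepsilon_0$, so that $F^\omega$ is unimodal with negative Schwarzian derivative whenever $\|\omega\|_{C^3}\le\varepsilon_0$.

Let $\Omega$ be the set of such $\omega$ which tend to zero at $-\infty$ together with their first three derivatives. It is a complete metric space. For $\omega\in\Omega$, the map $F^\omega$ is $C^2$ with $D^2F^\omega(0)=-4$, and $F^\omega_t\in\SU$ for $t\in[1/2,1]$. The compactly supported $\omega$ of norm less than $\varepsilon_0$ form a dense subset $\Omega_0$, and for these $F^\omega_t\in\A$.

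Fix a rich slope, and let $\nu$ be its kneading sequence. By (T4), for each $\omega\in\Omega$ some $F_t^\omega$ with $t\in[1/2,1]$ has kneading sequence $\nu$. Let $Q$ be such a map for $\omega=0$. It is a richly recurrent quadratic polynomial without homtervals. For $k\in\mathbb N$ define two subsets of $\Omega$:
\begin{itemize}
\item $\omega\in\mathcal W_k$ if some $F^\omega_t$ with $t\in[1/2,1]$ has kneading sequence $\nu$ and a homterval of length at least $1/k$;
\item $\omega\in\mathcal G_k$ if some $F^\omega_t$ with $t\in[1/2,1]$ is conjugate to $Q$ by a $k$-qs map.
\end{itemize}
We show that both sets are closed and nowhere dense.

Consider a $C^1$ limit of maps with kneading sequence $\nu$. Its critical point is not periodic, since otherwise nearby maps would have eventually periodic kneading sequences. So the limit has kneading sequence $\nu$. A non-degenerate limit of homtervals is a homterval. Hence $\mathcal W_k$ is closed. It is disjoint from $\Omega_0$ by (T1) and (T3), so it is nowhere dense.

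The set $\mathcal G_k$ is closed by compactness of $k$-qs maps. Suppose that it contains a neighbourhood of some $\omega_0\in\Omega_0$. Let $\chi\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For a fixed small $\varepsilon>0$, all the functions
\[
\omega_n(u)=\omega_0(u)+\varepsilon\big(\chi(u)-\chi(u+n)\big)
\]
belong to $\mathcal G_k$. The maps $F^{\omega_n}$ converge uniformly to $F^{\omega_\infty}$, where $\omega_\infty=\omega_0+\varepsilon\chi$. By compactness, some $F_t^{\omega_\infty}$ is qs conjugate to $Q$. But this map lies in $\SU$ and has asymmetry $e^{-\varepsilon/2}\ne1$. This contradicts Theorem~\ref{thm:A}(3).

By Baire's theorem, some $\omega\in\Omega$ lies in none of the sets $\mathcal W_k$ and $\mathcal G_k$. Choose $t$ so that $f=F^\omega_t$ has kneading sequence $\nu$. Then $f$ has no homtervals, so it is conjugate to $Q$ by (T2). It is not qs conjugate to $Q$.
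\end{proof}

\section{Changing the order of a critical point}\label{sec:surgery}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $c=0$, and let $\ell$ be its order. A \emph{pullback} of an interval is a component of its preimage under some $f^n$ with $n\ge1$.

\smallskip\noindent\emph{Step 1: Expansion near $c$.}
Choose $\rho$ so that $(-2\rho,2\rho)$ is disjoint from $P(f)\cup\partial M$ and contains no other critical point. Every pullback of this interval is mapped onto it diffeomorphically, and omits $0$. By (K2), the distortion on the pullbacks of $V'=(-\rho,\rho)$ is bounded by some $K$.

Suppose that $y\in V'$, $n\ge1$ and $|f^n(y)|<\rho/2$. The pullback of $V'$ containing $y$ omits $0$, so it extends less than $|y|$ to one side of $y$. Hence
\begin{equation}\label{eq:expand}
|Df^n(y)|\ge\frac{\rho}{2K|y|}.
\end{equation}
Let $r\ll\rho$ and $V''=(-2r,2r)$. By \eqref{eq:expand},
\begin{equation}\label{eq:small}
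\text{every pullback of $V''$ which meets $V''$ has length less than $r/2$.}
\end{equation}

Let $U=(-r/2,r/2)$, and let $V_n$ be the component of $\bigcup_{j=0}^nf^{-j}(U)$ containing $0$. We claim that $V_n\subset(-r,r)$. Let $Z$ be a component of $\bigcup_{j=1}^nf^{-j}(U)$ which meets $U$, and let $j\ge1$ be the first time that $f^j(Z)$ meets $U$. Then $f^j(Z)\subset V_{n-j}$. By induction and \eqref{eq:small}, $|Z|<r/2$, and the claim follows.

So $V=\bigcup V_n$ lies in $(-r,r)$, and no point of $\partial V$ ever enters $V$. The set of points which enter $V$ at a positive time is therefore a disjoint union of intervals $D$, which we call entry domains. Each is contained in $V$ or disjoint from it, and the first entry map $E_D\colon D\to V$ is a diffeomorphism. If $D\subset V$, then $|DE_D|\ge2$ by \eqref{eq:expand}.

\smallskip\noindent\emph{Step 2: The map $f_1$.}
Fix an odd increasing homeomorphism $\Theta$ of $\R$ which is a $C^\infty$ diffeomorphism away from $0$, is the identity outside $[-1,1]$, and equals $u^{\ell'/\ell}$ for small $u>0$. Near $0$ put
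\[
\theta(x)=\phi^{-1}\big(\varepsilon\,\Theta(\phi(x)/\varepsilon)\big),
\]
with $\varepsilon$ so small that $\theta$ is the identity outside a compact subset of $U$. Extend $\theta$ by the identity. Then $\theta$ is qs. Moreover $D\theta(x)\ge c_0|\theta(x)|/|x|$ on $V\setminus\{0\}$, where $c_0>0$ does not depend on $r$ or $\varepsilon$.

The map $f_1=f\circ\theta$ lies in $\A$, has order $\ell'$ at $0$, and has the same critical points and critical orbits as $f$. Its first return map to $V$ has branches $E_D\circ\theta$ with $D\subset V$. By \eqref{eq:expand},
\[
|D(E_D\circ\theta)(x)|\ge\frac{c_0\rho}{2K|x|}\ge2
\]
if $r$ is small. So all periodic orbits of $f_1$ are repelling, and (K2) and (T1) apply to $f_1$. In particular, $f_1$ also has bounded distortion on its pullbacks of $V'$.

\smallskip\noindent\emph{Step 3: The conjugacy.}
For an increasing homeomorphism $\zeta$ of $\overline V$, let $\zeta^*$ be the homeomorphism of $M$ which equals $E_D^{-1}\circ\zeta\circ E_D$ on each entry domain $D$ and is the identity elsewhere.

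By Steps 1 and 2, the operators $\zeta\mapsto\zeta^*\circ\theta|_{\overline V}$ and $\zeta\mapsto\theta^{-1}\circ\zeta^*|_{\overline V}$ both contract the uniform metric by a factor $1/2$. Their iterates, starting from the identity, are mutually inverse. So they converge to mutually inverse homeomorphisms, and the first limit satisfies $\zeta=\zeta^*\circ\theta$ on $\overline V$.

Put $\eta=\zeta^*\circ\theta$. It equals $\zeta$ on $V$ and $\zeta^*$ outside $V$. The definition of $\zeta^*$ then gives $f\circ\zeta^*=\eta\circ f$, and hence $f\circ\eta=\eta\circ f_1$. The critical points lie in no entry domain, so $\eta$ fixes them. By \eqref{eq:small}, $\eta(V'')\subset V'$.

\smallskip\noindent\emph{Step 4: The conjugacy is qs.}
Let $T$ be a union of two adjacent intervals of equal length. Let $n$ be the largest positive integer for which $f_1^n(T)$ meets $V$ and is contained in $V''$, and put $n=0$ if there is none. It is finite because $f_1$ has no homtervals.

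The distortion of $f_1^n$ on $T$ and that of $f^n$ on $\eta(T)$ are bounded. Since $\theta$ is qs, the interval $T_1=\theta(f_1^n(T))$ is divided into two parts of comparable length. As $f^n(\eta(T))=\zeta^*(T_1)$, it suffices to show that $\zeta^*$ maps each of these parts to an interval of length comparable to $|T_1|$.

Let $D$ be an entry domain which meets $T_1$, and let $D''\supset D$ be the corresponding pullback of $V''$. We claim that $T_1\not\subset D''$. Otherwise, let $j\ge1$ be the first time that $f^j(T_1)$ meets $V$. Then $f_1^{n+j}(T)=f^j(T_1)\subset f^j(D'')$. The last interval is either $V''$ or a pullback of $V''$ which meets $V$. By \eqref{eq:small} it is contained in $V''$, contradicting the choice of $n$.

So $T_1$ contains a component of $D''\setminus D$, and $|D|\le2K|T_1|$. The map $\zeta^*$ preserves each entry domain and fixes all other points. Hence $|\zeta^*(T_1)|\le(1+4K)|T_1|$.

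For the lower bound, let $J$ be one of the two parts of $T_1$. It contains an interval $J'$ with $|J'|\ge|J|/3$ which either has both endpoints fixed by $\zeta^*$ or lies in a single entry domain $D$. In the first case $|\zeta^*(J')|=|J'|$. In the second case $|J'|\asymp|D|\asymp|T_1|$. Then the bounded distortion of $E_D$ and the uniform continuity of $\zeta^{-1}$ give $|\zeta^*(J')|\asymp|D|$. Thus $\eta$ is qs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Apply Theorem~\ref{thm:B} in turn to each critical point of $f$ outside $P(f)$. Take $\ell'=2$ at turning points and $\ell'=3$ at the other critical points. Do the same for $\tilde f$. The resulting maps are qs conjugate to $f$ and $\tilde f$ respectively, and they satisfy the hypotheses of Theorem~\ref{thm:CvS}.
\end{proof}

\section{Maps with bounded geometry}\label{sec:bg}

The two assertions of Theorem~\ref{thm:C} are Propositions~\ref{prop:bg} and~\ref{prop:fib}.

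\subsection{Rigidity}

\begin{lem}\label{lem:laps}
Let $f$ have bounded geometry. Then every lap is eventually cut into two laps, and any two adjacent laps of $f^n$ have comparable lengths, uniformly in $n$.
\end{lem}

\begin{proof}
Let $p$ be precritical of depth $j$. Let $H_p$ be the lap of $f^j$ containing $p$, and write $f^j(H_p)=[-a,b]$. Let $z^-$ and $z^+$ be the largest closest precritical points below $a$ and $b$ respectively, and let $K_p\subset H_p$ be the preimage of $[-z^-,z^+]$. By (a) and (b), we have $z^-\asymp a\asymp b\asymp z^+$, and $[-z^-,z^+]$ is uniformly well inside $[-a,b]$. So $f^j$ has bounded distortion on $K_p$, by (K1).

We first show that every lap $H$ is eventually cut into two pieces of comparable length. Suppose that both endpoints of $H$ are precritical. They have different depths. Let $p$ be the one of smaller depth $j$. Then $f^j(H)=\pm[0,z_k]$ for some $k$, so $H\subset K_p$. The lap $H$ is next cut at the preimage of $\pm z_{k+1}$, and the pieces are comparable by (a).

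Up to reflection, the remaining laps are $[-1,1]$ and $[-1,p_n]$, where $p_0=0$ and $p_{n+1}$ is the negative preimage of $p_n$. The lap $[-1,p_n]$ is cut at $p_{n+1}$. The minimum principle for negative Schwarzian derivative shows that $p_n\to-1$. So $(p_n+1)/(p_{n+1}+1)\to Df(-1)>1$, and the pieces are again comparable.

Now let $H^-,H^+$ be adjacent laps of $f^n$, with common endpoint $p$ of depth $j<n$. Each of them is either contained in $K_p$ or is a whole component of $H_p\setminus\{p\}$. In the second case, its intersection with $K_p$ is one of the two pieces into which it is next cut. So in both cases $|H^\pm|\asymp|H^\pm\cap K_p|$.

Let $[0,z]$ be the lap of $f^{n-j}$ to the right of $0$. The images of $H^\pm\cap K_p$ under $f^j$ have lengths $\min(z,z^-)$ and $\min(z,z^+)$. These are comparable, and the distortion is bounded. Hence $|H^-|\asymp|H^+|$.
\end{proof}

\begin{prop}\label{prop:bg}
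Two even maps in $\SU$ with bounded geometry and the same kneading sequence are qs conjugate.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:laps}, neither map has a homterval, so (T2) gives a conjugacy $h$. Let $I,I'$ be adjacent intervals of equal length, and let $n$ be minimal such that $I\cup I'$ contains a lap of $f^n$. Then $I\cup I'$ is covered by at most four consecutive laps of $f^n$. By Lemma~\ref{lem:laps}, these have lengths $O(|I|)$, and their images under $h$ are comparable to each other.

Cut each of these laps into its two pieces, and repeat this $m$ times. For some $m$ depending only on $f$, all the resulting pieces are shorter than $|I|/2$. Then each of $I$ and $I'$ contains a piece. By Lemma~\ref{lem:laps} for $\tilde f$, the image of any piece has length comparable to that of the image of the lap containing it. Hence $|h(I)|\asymp|h(I')|$.
\end{proof}

\subsection{Fibonacci maps}
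Let $S_0=1$, $S_1=2$ and $S_{m+1}=S_m+S_{m-1}$. An even map $f\in\SU$ is a Fibonacci map if $z_m$ has depth $S_m$ for every $m$. This determines the kneading sequence. Put $c_i=f^i(0)$ and $d_m=|c_{S_m}|$. We use the following combinatorial facts, see \cite{LM} and Section 2 of \cite{BKNS}.
\begin{enumerate}
\item[(F1)] $z_{m-1}<d_m<z_{m-2}$, and $|c_i|\ge d_m$ for $0<i<S_{m+1}$.
\item[(F2)] The points $c_{S_m}$ and $c_{S_{m+2}}$ lie on opposite sides of $0$.
\item[(F3)] For large $m$, the map $f^{S_m-1}$ sends an interval containing $f(0)$, with left endpoint $f(z_{m-1})$, diffeomorphically onto the interval bounded by $c_{S_{m-2}}$ and $c_{S_{m-4}}$.
\end{enumerate}

\begin{prop}\label{prop:fib}
An even Fibonacci map in $\SU$ of order $\ell>2$ has bounded geometry.
\end{prop}

\begin{proof}
Let $\xi(x)=f(0)-f(x)$. Then $\xi(x)\asymp x^\ell$, and $\log(\xi(x)/\xi(y))\asymp\log(x/y)$ for $0<y<x\le1$.

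Consider $G_m(u)=\pm f^{S_m-1}(f(0)-u)$, with the sign chosen so that $G_m(0)=d_m$. By (F1)--(F3), for large $m$ this is a decreasing diffeomorphism with negative Schwarzian derivative, and it takes the following values:
\[
\begin{array}{c|ccccccc}
u&\xi(z_{m-1})&\xi(d_{m+1})&\xi(z_m)&\xi(d_{m+2})&\xi(z_{m+1})&0&-t_m\\ \hline
G_m(u)&-d_{m-2}&-d_{m+2}&0&y_m&z_{m-1}&d_m&d_{m-4}
\end{array}
\]
Here $t_m>0$ and $y_m=|c_{S_m+S_{m+2}}|\ge d_{m+2}$.

\smallskip\noindent\emph{Step 1: Koebe space.}
Apply the cross-ratio inequality in (K1) to $[0,\xi(d_{m+2})]\subset[-t_m,\xi(z_m)]$. It gives
\[
\frac{\xi(d_{m+2})}{\xi(z_m)-\xi(d_{m+2})}\le\frac{d_{m-4}\,(d_m-y_m)}{y_m\,(d_{m-4}-d_m)}.
\]
Using $z_m<d_{m+1}$ and $y_m\ge d_{m+2}$, we obtain
\[
1-\frac{d_m}{d_{m-4}}\le\Big(\frac{d_m}{d_{m+2}}-1\Big)\Big(\frac{\xi(d_{m+1})}{\xi(d_{m+2})}-1\Big).
\]
Put $s_m=\log(d_{m-4}/d_m)>0$. If $s_{m+2}\le\varepsilon$, the right-hand side is $O(\varepsilon^2)$. So for small $\varepsilon$, the inequality $s_{m+2}\le\varepsilon$ implies $s_m\le\varepsilon$. Taking $\varepsilon$ smaller than two consecutive initial values of $s_m$, we conclude that $\inf s_m>0$.

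Thus $[-d_{m+2},d_m]$ is uniformly well inside $[-d_{m-2},d_{m-4}]$. By (K1), $G_m$ has bounded distortion on $[0,\xi(d_{m+1})]$.

\smallskip\noindent\emph{Step 2: Bounded ratios.}
Bounded distortion and the table give
\[
\frac{\xi(d_{m+1})}{\xi(z_m)}-1\asymp\frac{d_{m+2}}{d_m},\qquad
\frac{\xi(z_{m+1})}{\xi(z_m)}\asymp1-\frac{z_{m-1}}{d_m}.
\]
The first estimate shows that
\begin{equation}\label{eq:fib}
z_m\asymp d_{m+1}\qquad\text{and}\qquad1-\frac{z_m}{d_{m+1}}\asymp\frac{d_{m+2}}{d_m}.
\end{equation}
The second then yields $(d_{m+2}/d_{m+1})^\ell\asymp d_{m+1}/d_{m-1}$. With $\mu_m=\log(d_m/d_{m+1})$, this says
\[
\ell\mu_{m+1}=\mu_m+\mu_{m-1}+O(1).
\]
Since $\ell>2$, the sequence $\mu_m$ is bounded. By \eqref{eq:fib}, $z_{m+1}\asymp z_m$, and $z_m\le(1-\delta)d_{m+1}$ for some $\delta>0$. As $d_{m+1}<z_{m-1}$, condition (a) follows.

\smallskip\noindent\emph{Step 3: Images of laps.}
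By (F1), the iterates of the interval bounded by $0$ and $c_{S_m}$ first contain $0$ in their interior at time $S_{m-1}$. The image at that time is bounded by $c_{S_{m-1}}$ and $c_{S_{m+1}}$. By induction, all but finitely many of the intervals $[-a,b]$ in condition (b) have $\{a,b\}=\{d_m,d_{m-2}\}$ for some $m$.

We have $d_m\asymp d_{m-2}$, and the largest $z_k$ below $d_m$ is $z_{m-1}\le(1-\delta)d_m$. The finitely many exceptions only affect the value of $\delta$. This proves (b).
\end{proof}

\end{document}
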